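\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bD}{\overline{\mathcal{D}}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tB}{\widetilde{B}}

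\begin{document}
\title[MHD and KdV limits for the VM system]{MHD and KdV limits for the collisionless Vlasov--Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Vlasov--Maxwell system and magnetohydrodynamics (MHD) describe a magnetized plasma at the kinetic and the fluid level. Chew, Goldberger and Low predicted in 1956 that, for flows across the magnetic field, the first leads to the second without any collisions. In 1960 Gardner and Morikawa obtained the Korteweg--de Vries (KdV) equation for long waves in this geometry. We justify both limits for the multi-species Vlasov--Maxwell system in two space and two velocity dimensions, with temperatures, masses and speed of light held fixed. Let $\eps$ be the ratio of the Larmor radius to the wavelength. Near any smooth MHD flow with positive magnetic field and speed below that of light, the distribution functions stay within $O(\eps)$ of local Maxwellians. Under the Gardner--Morikawa transformation
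$$(t,x_1)\to(\eps^3t,\eps(x_1-ct)),$$
waves of amplitude $\eps^2$ follow the KdV equation with error $O(\eps^3)$ on any finite interval of the slow time. The results hold for classical solutions and for the global weak solutions of DiPerna--Lions type. The proof combines a macro-micro decomposition around local Maxwellians with a weighted energy, whose weight is chosen separately for each level set of the distribution function.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem}
A hot magnetized plasma is governed by the Vlasov--Maxwell (VM) system, but its large-scale motion is usually computed from MHD or from a dispersive model such as KdV. Fluid equations are normally justified by collisions, which drive the distribution function to a local Maxwellian. In many plasmas collisions are negligible. It has long been argued that, for motion across the magnetic field, the gyration of the particles takes their place \cite{CGL,GM}. In this paper we prove this.

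We consider finitely many species $s$, with masses $m_s>0$ and charges $q_s\ne0$, and put $\kappa_s=q_s/m_s$. For $y\in\R^2$ let $y^\perp=(y_2,-y_1)$. The VM system in the plane perpendicular to the magnetic field is
\begin{equation}\label{VM}
\left\{\begin{aligned}
&\partial_tf_s+v\cdot\nabla_xf_s+\frac{\kappa_s}{\eps}(E+Bv^\perp)\cdot\nabla_vf_s=0,\\
&\lambda^2\partial_tE-\nabla^\perp B=-\frac{j}{\eps},\qquad \partial_tB+\dv E^\perp=0,\qquad \lambda^2\dv E=\frac{\sigma}{\eps},\\
&(\sigma,j)=\sum_sq_s\int_{\R^2}(1,v)f_s\,dv .
\end{aligned}\right.
\end{equation}
Here $x\in\T^2$ and $v\in\R^2$. The field $E$ lies in the plane, $B$ is the normal component of the magnetic field, and $1/\lambda>0$ is the speed of light. The parameter $\eps$ comes only from the change of variables $(t,x)=\eps(\bar t,\bar x)$ in the unscaled system. Everything else is fixed as $\eps\to0$.

The formal limit of \eqref{VM} involves densities $n_s$, temperatures $\theta_s$ (per unit mass), a common velocity $u$ and a field $B^0$. Set
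$$\rho=\sum_sm_sn_s,\qquad P=\sum_sm_sn_s\theta_s,\qquad E^0=-B^0u^\perp,\qquad D_t=\partial_t+u\cdot\nabla .$$
The limit system is
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&(D_t+\dv u)(n_s,\theta_s,B^0)=0,\qquad \textstyle\sum_sq_sn_s=0,\\
&\rho D_tu+\nabla\big(P+\tfrac12(B^0)^2\big)+\lambda^2\big(B^0\partial_t(B^0u)-E^0\dv E^0\big)=0 .
\end{aligned}\right.
\end{equation}
In particular $D_t\rho+\rho\dv u=0$ and $D_tP+2P\dv u=0$. This is compressible MHD with the adiabatic exponent $2$ of \cite{CGL}. The terms with $\lambda^2$ are the displacement current and the electric force, cf.\ \cite{Gombosi}.

For the long wave limit we fix a constant state $(n_s,u,\theta_s,B^0)=(N_s,0,\vartheta_s,1)$ with $N_s,\vartheta_s>0$ and $\sum_sq_sN_s=0$. Put $\rho_s=m_sN_s$, $\rho_*=\sum_s\rho_s$, $p_*=\sum_s\rho_s\vartheta_s$, and
\begin{equation}\label{speed}
c=\Big(\frac{1+2p_*}{\rho_*+\lambda^2}\Big)^{1/2},\qquad d_s=\frac{c^2-\frac32\vartheta_s}{\kappa_s},\qquad d=\frac{\sum_s\rho_sd_s}{\rho_*+\lambda^2}.
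\end{equation}
The number $c$ is the magnetosonic speed. In the Gardner--Morikawa variables
$$X=x_1-ct=\eps(\bar x_1-c\bar t\,),\qquad \tau=\eps^2t=\eps^3\bar t,$$
the amplitude $a(\tau,X)$ of a long wave will satisfy
\begin{equation}\label{KdV}
\partial_\tau a+\alpha a\,\partial_Xa+\beta\,\partial_X^3a=0,
\end{equation}
where
\begin{equation}\label{coef}
\alpha=\frac{3c\rho_*}{2(\rho_*+\lambda^2)},\qquad
\beta=\frac{1}{2c(\rho_*+\lambda^2)}\Big\{\lambda^2d^2+\sum_s\rho_s\Big[(d_s-d)^2+\frac{\vartheta_s(c^2+3\vartheta_s)}{4\kappa_s^2}\Big]\Big\}.
\end{equation}
Since $\beta>0$, smooth periodic data give global smooth solutions of \eqref{KdV}; see \cite{BS,CKSTT}.

\subsection{Macro-micro decomposition}
Given $n_s,\theta_s>0$ and $u$, let $w=v-u$ and
\begin{equation}\label{Max}
M_s=\frac{n_s}{2\pi\theta_s}\exp\Big(-\frac{|w|^2}{2\theta_s}\Big).
\end{equation}
We compare $f_s$ with $M_s(1-G_s)$. The macroscopic part $M_s$ is determined by \eqref{MHD} or \eqref{KdV}, and the microscopic correction $G_s$ is a small polynomial in $v$. In collisional theory such a correction is found by inverting the linearized collision operator. Here we invert the gyration operator
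$$L=w^\perp\cdot\nabla_v .$$
It generates the rotations of $w$. It is skew-symmetric, so it gives no dissipation.

\subsection{Notation, energy functional and solutions}
We write $\|\cdot\|$ for the norm of $L^2(\T^2)$, and $A\lesssim A'$ for $A\le CA'$ with $C$ independent of $\eps$. The distance from the fluid state is measured by
\begin{equation}\label{E}
\cE(t)=\sum_s\iint\Big(f_s\log\frac{f_s}{M_s}-f_s+M_s\Big)dv\,dx+\|E-E^0\|^2+\|B-B^0\|^2 .
\end{equation}
Throughout, $\Lambda$ is a fixed constant and the initial data satisfy
\begin{equation}\label{data}
0\le f_s^{\rm in}\le\Lambda,\qquad |v|^2f_s^{\rm in}\in L^1,\qquad E^{\rm in},B^{\rm in}\in L^2,\qquad \eps\lambda^2\dv E^{\rm in}=\sigma^{\rm in}.
\end{equation}

A solution is \emph{classical} if $E,B$ are $C^1$ and each $f_s$ is constant along characteristics. To define weak solutions, let $\cK$ be the convolution in $x$ with a standard even mollifier of width $\nu$. The \emph{regularized system} is obtained from the evolution equations in \eqref{VM} by using $\cK E,\cK B$ in the Vlasov equations and $\cK j$ in Amp\`ere's law. Its data are $(f_s^{\rm in}\one_{|v|\le1/\nu},\cK E^{\rm in},\cK B^{\rm in})$. A \emph{DiPerna--Lions solution} is any weak-$*$ limit of its solutions along a sequence $\nu\to0$. Such limits exist for all data \eqref{data} and are global weak solutions of \eqref{VM}; see \cite{DL,Rein} and Section \ref{s5}.

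\subsection{Main results}
In both theorems a solution means either a DiPerna--Lions solution, for which the estimates hold for almost every $t$, or a classical solution on its interval of existence.

\begin{theorem}[MHD limit]\label{thmM}
Let $(n_s,\theta_s,u,B^0)$ be a smooth solution of \eqref{MHD} on $[0,T]\times\T^2$ with $n_s,\theta_s,B^0>0$ and $\lambda|u|<1$. There are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$, every solution of \eqref{VM} with data \eqref{data} satisfies
$$\cE(t)\le C\big(\cE(0)+\eps^2\big),\qquad 0\le t\le T .$$
\end{theorem}

\begin{theorem}[KdV limit]\label{thmK}
Let $T>0$ and let $a$ be a smooth solution of \eqref{KdV}--\eqref{coef} on $[0,T]\times\T$. Define $M_s$ and $\cE$ by
\begin{equation}\label{wave}
B^0=1+\eps^2a(\eps^2t,x_1-ct),\quad (n_s,\theta_s)=(N_s,\vartheta_s)B^0,\quad u=(c(B^0-1),0),\quad E^0=-B^0u^\perp .
\end{equation}
There are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$, every solution of \eqref{VM} with data \eqref{data} satisfies
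$$\cE(t)\le C\big(\cE(0)+\eps^6\big),\qquad 0\le t\le T/\eps^2 .$$
In particular, if $\cE(0)\lesssim\eps^6$, then $\|\eps^{-2}(B-1)-a(\eps^2t,x_1-ct)\|\lesssim\eps$ on this interval.
\end{theorem}

We add some comments on these statements.

\begin{remark}\label{rem1}
By Lemma \ref{lemmom} below,
$$\|f_s-M_s\|_{L^2_{x,v}}+\iint(1+|v|^2)|f_s-M_s|\,dv\,dx\lesssim\cE^{1/2}+\cE .$$
So density, momentum and pressure converge strongly. Data with $\cE(0)$ of the required size exist. In Theorem \ref{thmK}, the triple $(M_s,E^0,B^0)|_{t=0}$ satisfies Gauss's law and has $\cE(0)=0$. In Theorem \ref{thmM}, the triple $(M_s(1-\eps\zeta_s),E^0,B^0)|_{t=0}$, with $\zeta_s$ from \eqref{zeta}, satisfies Gauss's law and has $\cE(0)\lesssim\eps^2$. Perturbations of these data need not be smooth, and may depend on $x_2$.
\end{remark}

\begin{remark}
Write $P=\rho^2e^{S}$. Then \eqref{MHD} gives conservation laws for $\rho$, $\rho S$, $B^0$ and $(\rho+\lambda^2(B^0)^2)u$. The conserved energy $\frac12(\rho+\lambda^2(B^0)^2)|u|^2+P+\frac12(B^0)^2$ is a strictly convex function of these variables where $\lambda|u|<1$. The system is therefore symmetric hyperbolic \cite{FL}. Smooth data of any size in this region give local smooth solutions, which depend continuously on $\lambda\ge0$ \cite{Kato}. Letting $\eps\to0$ and then $\lambda\to0$ gives the usual ideal MHD equations.
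\end{remark}

\begin{remark}
For two species with charges $\pm1$, setting $\lambda=\vartheta_s=0$ in \eqref{coef} gives the cold plasma values $\alpha=\frac32c$ and $\beta=\frac12c^3m_1m_2$. The terms containing $\vartheta_s$ are finite Larmor radius effects.
\end{remark}

\begin{remark}
The transverse geometry is essential to the proof, and the constants depend on $\lambda$. We do not prove that classical solutions stay smooth, or that weak solutions are unique.
\end{remark}

\subsection{Relevant literature}
The fluid closure for a collisionless plasma goes back to Chew, Goldberger and Low \cite{CGL}. Gardner and Morikawa \cite{GM} derived KdV formally for a cold plasma. Formal treatments of warm plasmas include \cite{KS,MS}.

Rigorous KdV limits are known for fluid models. We mention Guo--Pu \cite{GP} and Lannes--Linares--Saut \cite{LLS} for the Euler--Poisson system, and Pu--Li \cite{PL} for cold hydromagnetic waves. At the kinetic level, Han-Kwan \cite{HK} used relative entropy to derive KdV from the Vlasov--Poisson system when the ion temperature tends to zero. Duan, Yang and Yu \cite{DYY} treated warm ions for the Vlasov--Poisson--Landau system with strong collisions. Duan, Li, Yang and Yang \cite{DLYY} studied a weakly collisional regime with a cold-ion limit. These three kinetic results are electrostatic.

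For the VM system without collisions, Brenier--Mauser--Puel \cite{BMP} and Puel--Saint-Raymond \cite{PSR} obtained incompressible fluid limits near monokinetic states, using Brenier's modulated energy \cite{Br}. Limits with a strong external magnetic field are studied in \cite{GSR,CI}. With collisions, see Jang--Masmoudi \cite{JM} for formal derivations of MHD, and Ars\'enio--Saint-Raymond \cite{ASR} for viscous incompressible limits. We know of no earlier proof that the collisionless VM system at positive temperature converges to compressible MHD or to KdV.

\subsection{Ideas of the proof}
The first ingredient is the scheme of \cite{DYY}. One applies the Gardner--Morikawa scaling, decomposes around a local Maxwellian, and subtracts an explicit microscopic correction that cancels the singular linear terms. The remainder is then estimated in a weighted energy that depends on the small parameters. We follow this scheme with gyration in place of collisions. The dissipation that closes the estimates in \cite{DYY} is no longer available.

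The second ingredient is a cancellation. We use a relative entropy, as in \cite{Yau}, multiplied by the local temperature. Its terms of order $1/\eps$ then equal the work of the perturbed fields in the frame moving with $u$. They cancel against the field energy minus $u$ times the field momentum, in the spirit of \cite{BMP,PSR}.

The third ingredient handles large velocities. A temperature gradient produces terms cubic in $v$, which the entropy does not control. This is a well-known obstacle in compressible limits \cite{SR}. We use the fact that every level set of $f_s$ is transported. Level sets were used for homogeneous equilibria by Gardner \cite{Ga} and Marchioro--Pulvirenti \cite{MP}. To the level $e^{-\ell}$ we attach its own weight $\psi_\ell$. For $|w|\lesssim\ell$ it is built from an approximate invariant of the particle motion, as in Kruskal's theory \cite{Kr}. For larger $|w|$ it is the kinetic energy, up to a function of $(t,x)$. The growth rate is then uniform in $\ell$. The remaining errors are polynomial in $\ell$, so they are integrable against $e^{-\ell}d\ell$.

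Section \ref{s2} constructs the approximate solutions. Section \ref{s3} studies the weights, and Section \ref{s4} proves the stability estimate. The theorems are proved in Section \ref{s5}.

\section{Approximate solutions}\label{s2}

\subsection{Admissible profiles}
Let $\eps^2\le\delta\le1$ be the amplitude of the wave, and let $0\le t\le T/\delta$. We write $\cO(r)$ for a polynomial in $v$, of degree bounded independently of $\eps$, whose coefficients and their first derivatives in $(t,x)$ are $O(r)$. Given fields $\bar E,\bar B$, set
$$\bD_s=\partial_t+v\cdot\nabla_x+\frac{\kappa_s}{\eps}(\bar E+\bar Bv^\perp)\cdot\nabla_v .$$
Given also a charge $\bar\sigma$ and a current $\bar j$, define the residuals
\begin{equation}\label{res}
r_A=\lambda^2\partial_t\bar E-\nabla^\perp\bar B+\frac{\bar j}{\eps},\qquad r_F=\partial_t\bar B+\dv\bar E^\perp,\qquad r_G=\lambda^2\dv\bar E-\frac{\bar\sigma}{\eps}.
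\end{equation}

\begin{definition}
A smooth family $(n_s,\theta_s,u,G_s,\bar E,\bar B)$ is an \emph{admissible profile of amplitude $\delta$} if the following hold uniformly in $\eps$, with $J_s=-\log M_s+G_s$.
\begin{enumerate}
\item[(P1)] The functions $n_s,\theta_s,\bar B$ are bounded above and away from zero, and $\sup\lambda|u|<1$. The first and second derivatives of $n_s,\theta_s,u,\bar B$ are $O(\delta)$.
\item[(P2)] $G_s=\cO(\eps\delta)$ and $|\bar E+\bar Bu^\perp|\lesssim\eps\delta$.
\item[(P3)] $\bD_sJ_s=\cO(\eps\delta^2)$ and $|r_A|+|r_F|+|u||r_G|\lesssim\eps\delta^2$, where $\bar\sigma,\bar j$ are the charge and current of the distributions $M_s(1-G_s)$.
\end{enumerate}
\end{definition}

We shall write $-\log M_s=|w|^2/(2\theta_s)+Z_s$, where $Z_s=\log(2\pi\theta_s/n_s)$.

\subsection{MHD expansion}
\begin{lemma}\label{lemM}
Under the assumptions of Theorem \ref{thmM}, there are $G_s$ such that $(n_s,\theta_s,u,G_s,E^0,B^0)$ is an admissible profile of amplitude $1$.
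\end{lemma}
\begin{proof}
Here $E^0+B^0v^\perp=B^0w^\perp$, and $D_tZ_s=0$, $D_t\theta_s=-\theta_s\dv u$ by \eqref{MHD}. Let $\Sigma$ be the trace-free symmetric part of $\nabla u$. Then
$$\bD_s(-\log M_s)=-\frac{w\cdot Y_s+w\cdot\Sigma w}{\theta_s},\qquad Y_s=D_tu+\frac{|w|^2}{2\theta_s}\nabla\theta_s-\theta_s\nabla Z_s .$$
We have $L(w\cdot Y_s^\perp)=w\cdot Y_s$ and $L(w^\perp\cdot\Sigma w)=-2w\cdot\Sigma w$. Define
\begin{equation}\label{zeta}
G_s=\frac{\eps}{\kappa_sB^0\theta_s}\Big(w\cdot Y_s^\perp-\frac12w^\perp\cdot\Sigma w\Big)+\eps\zeta_s,\qquad
\zeta_1=-\frac{\lambda^2\dv E^0}{q_1n_1},\qquad \zeta_s=0\quad(s\ne1).
\end{equation}
Then $\bD_sJ_s=(\partial_t+v\cdot\nabla_x)G_s=\cO(\eps)$.

The bracket in \eqref{zeta} has zero angular mean in $w$. Hence $\bar\sigma=\eps\lambda^2\dv E^0$, that is, $r_G=0$. Faraday's law $r_F=0$ is the equation for $B^0$. Finally,
$$\frac1{\theta_s}\int\frac{|w|^2}{2}Y_sM_s\,dv=n_s(D_tu+2\nabla\theta_s-\theta_s\nabla Z_s)=n_sD_tu+\nabla(n_s\theta_s),$$
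so that
$$\bar j=\bar\sigma u-\frac{\eps}{B^0}(\rho D_tu+\nabla P)^\perp .$$
Since $B^0u=(E^0)^\perp$, the vector $-B^0r_A$ is the image under $\perp$ of the left side of the momentum equation in \eqref{MHD}. Thus $r_A=0$.
\end{proof}

\subsection{KdV expansion}
\begin{lemma}\label{lemK}
Under the assumptions of Theorem \ref{thmK}, the functions $n_s,\theta_s,u$ in \eqref{wave} are part of an admissible profile of amplitude $\eps^2$, with $|\bar E-E^0|+|\bar B-B^0|\lesssim\eps^3$.
\end{lemma}
\begin{proof}
The proof has four steps. In it, $L=v^\perp\cdot\nabla_v$, $z=|v|^2/2$, and $\mu_s$ is the Maxwellian \eqref{Max} of the constant state.

\medskip
\noindent\emph{Step 1. The linear operators.}
Put $[h]_s=(m_s/\vartheta_s)\int h\mu_s\,dv$. We shall use $\sum_s\kappa_s\rho_s=0$ and the Gaussian moments
\begin{gather*}
[z]_s=[v_i^2]_s=\rho_s,\qquad [z^2]_s=[zv_i^2]_s=2\rho_s\vartheta_s,\qquad [v_1^2v_2^2]_s=\rho_s\vartheta_s,\\
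[zv_1^2v_2^2]_s=3\rho_s\vartheta_s^2,\qquad [z^2v_i^2]_s=6\rho_s\vartheta_s^2 .
\end{gather*}
Let $\cP_n$ be the space of triples $W=((h_s)_s,E,b)$, where the $h_s$ are real polynomials in $v$ of degree at most $n$, $E\in\R^2$ and $b\in\R$. Its inner product is
$$\langle W,W'\rangle=\sum_s[h_sh_s']_s+\lambda^2E\cdot E'+bb'.$$
Define
\begin{align*}
\cA W&=\Big(\kappa_s(Lh_s+E\cdot v),\ -\lambda^{-2}\sum_s\kappa_s[vh_s]_s,\ 0\Big),\\
\cT W&=\big(v_1h_s,\ (0,\lambda^{-2}b),\ E_2\big),\\
\cQ(W,W')&=\Big(\kappa_s(E+bv^\perp)\cdot\nabla_vh_s',\ \frac{1}{2\lambda^2}\sum_s\kappa_s[\nabla_v(h_sh_s')]_s,\ 0\Big).
\end{align*}
The operator $\cT$ is symmetric. The operator $\cA$ is skew-symmetric and preserves $\cP_n$ for $n\ge1$. Its kernel $\cN_n$ in $\cP_n$ consists of the triples
\begin{equation}\label{ker}
V=(\varphi_s(z)-\xi\cdot v,\ -\xi^\perp,\ b),\qquad \xi\in\R^2,\quad b\in\R,
\end{equation}
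where the $\varphi_s$ are polynomials. Since $\cP_n$ has finite dimension, $\cA\cP_n$ is the orthogonal complement of $\cN_n$ in $\cP_n$. Two elements of the kernel are
$$W_1=(k,(0,c),1),\quad\text{where }k=-cv_1-z,\qquad\text{and}\qquad K=(-v_2,(-1,0),0).$$
Let $\gamma=v_2(\frac c2v_1+z-c^2)$ and $W_2^0=(-\gamma/\kappa_s,0,0)$. Then $(v_1-c)k=L\gamma$. By \eqref{speed}, $\sum_s[v_2\gamma]_s=2p_*-c^2\rho_*=\lambda^2c^2-1$. Therefore
\begin{equation}\label{W1}
(\cT-c)W_1=(L\gamma,(0,\lambda^{-2}-c^2),0)=-\cA W_2^0,\qquad \langle W_1,W_1\rangle=2c^2(\rho_*+\lambda^2).
\end{equation}

We claim that every polynomial triple $Y$ with $\langle Y,W_1\rangle=0$ can be written as
\begin{equation}\label{solv}
Y=(\cT-c)V+\cA W,\qquad \cA V=0,
\end{equation}
with polynomial triples $V,W$. Choose an even $n\ge2$ with $Y\in\cP_n$. Then $\cN_{n+1}=\cN_n$. The compression of $\cT-c$ to $\cN_n$ is symmetric, and it annihilates $W_1$ by \eqref{W1}.

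Conversely, suppose it annihilates $V$ in \eqref{ker}. Testing with $(\varphi_s',0,0)$ gives $c\varphi_s=-\xi_1z$. Testing with $(0,0,1)$ gives $\xi_1=cb$, and testing with $K$ gives $\xi_2=0$. So $V=bW_1$.

It follows that there is $V\in\cN_n$ such that $Y-(\cT-c)V\in\cP_{n+1}$ is orthogonal to $\cN_{n+1}$. This proves \eqref{solv}.

\medskip
\noindent\emph{Step 2. The dispersive terms.}
The moments in Step 1 give
\begin{gather*}
\langle(\cT-c)K,K\rangle=-c(\rho_*+\lambda^2),\qquad \langle(\cT-c)W_2^0,K\rangle=c\sum_s\rho_sd_s,\\
\langle(\cT-c)W_2^0,W_2^0\rangle=-c\sum_s\frac{\rho_s}{\kappa_s^2}\Big(c^4-\frac{11}{4}c^2\vartheta_s+3\vartheta_s^2\Big).
\end{gather*}
Let $W_2=W_2^0+dK$. Then $(\cT-c)W_2$ is orthogonal to $K$. By parity in $v_2$, it is also orthogonal to all triples \eqref{ker} with $\xi_2=0$. Hence there is $W_3^0$ with $\cA W_3^0=-(\cT-c)W_2$. Moreover,
\begin{align*}
\langle(\cT-c)W_3^0,W_1\rangle&=-\langle W_3^0,\cA W_2\rangle=-\langle(\cT-c)W_2,W_2\rangle\\
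&=c\sum_s\rho_s\Big(d_s^2+\frac{\vartheta_s(c^2+3\vartheta_s)}{4\kappa_s^2}\Big)-c(\rho_*+\lambda^2)d^2=\beta\langle W_1,W_1\rangle .
\end{align*}
Apply \eqref{solv} to $Y=\beta W_1-(\cT-c)W_3^0$ and set $W_3=W_3^0+V$, $W_4=W$. We obtain
\begin{equation}\label{lin}
\cA W_2+(\cT-c)W_1=0,\qquad \cA W_3+(\cT-c)W_2=0,\qquad \cA W_4+(\cT-c)W_3=\beta W_1 .
\end{equation}

\medskip
\noindent\emph{Step 3. The quadratic terms.}
One has $\cQ(W_1,W_1)=(-2c\kappa_sv_2,0,0)=-\cA W_5^0$, where $W_5^0=(0,(0,2c),0)$. By \eqref{W1},
$$\langle(\cT-c)W_5^0,W_1\rangle=2c(1-\lambda^2c^2).$$
Put $\cQ_{12}=\cQ(W_1,W_2)+\cQ(W_2,W_1)$, and let $k_s=-\gamma/\kappa_s-dv_2$ be the first component of $W_2$. Then
$$\langle\cQ_{12},W_1\rangle=\sum_s\kappa_s\big[k(c\partial_{v_2}+L)k_s-d\,k\partial_{v_1}k+c\,\partial_{v_2}(kk_s)\big]_s .$$
The terms containing $d$ are multiples of $\sum_s\kappa_s\rho_s=0$. Since $[kL\gamma]_s=c[v_2\gamma]_s$, the other terms give
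$$\langle\cQ_{12},W_1\rangle=-2c\sum_s[k\,\partial_{v_2}\gamma]_s=8cp_*-c^3\rho_* .$$
Using \eqref{speed} we find
$$\langle2(\cT-c)W_5^0+\cQ_{12},W_1\rangle=3c^3\rho_*=\alpha\langle W_1,W_1\rangle .$$
By \eqref{solv} there are $W_5\in W_5^0+\ker\cA$ and $W_6$ such that
\begin{equation}\label{quad}
\cA W_5+\cQ(W_1,W_1)=0,\qquad \cA W_6+2(\cT-c)W_5+\cQ_{12}=\alpha W_1 .
\end{equation}

\medskip
\noindent\emph{Step 4. The profile.}
With $a$ evaluated at $(\tau,X)$, set
$$W=(h_s,\bar E,b)=\eps^2aW_1+\eps^3a_XW_2+\eps^4(a_{XX}W_3+a^2W_5)+\eps^5(a_{XXX}W_4+aa_XW_6).$$
Let $\bar B=1+b$ and $J_s=-\log\mu_s+h_s/\vartheta_s$. From \eqref{wave},
$$\log(\mu_s/M_s)=\eps^2ak/\vartheta_s+\cO(\eps^4).$$
Hence $G_s=J_s+\log M_s=\cO(\eps^3)$. Also $|\bar E-E^0|+|\bar B-B^0|\lesssim\eps^3$. This gives (P1) and (P2).

Taylor's formula gives
$$M_s(1-G_s)=\mu_s\Big(1-\frac{h_s}{\vartheta_s}+\frac{h_s^2}{2\vartheta_s^2}\Big)+O(\eps^6\mu_s^{1/2}).$$
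Using $[vh]_s=\vartheta_s[\nabla_vh]_s$ in the quadratic part of the current, we get
$$\eps\big(\vartheta_s\bD_sJ_s,\ \lambda^{-2}r_A,\ r_F\big)=\eps(\partial_t+\cT\partial_{x_1})W+\cA W+\cQ(W,W)+(0,O(\eps^6),0).$$
Here $\partial_t=-c\partial_X+\eps^2\partial_\tau$. By \eqref{lin} and \eqref{quad}, the terms of order $\eps^2,\eps^3,\eps^4$ on the right vanish. The term of order $\eps^5$ is $(a_\tau+\alpha aa_X+\beta a_{XXX})W_1=0$. So $\bD_sJ_s=\cO(\eps^5)$ and $|r_A|+|r_F|\lesssim\eps^5$.

Finally, $\sum_s\kappa_s[k]_s=0$ and $[k_s]_s=0$, so $\bar\sigma=O(\eps^4)$. Since $\bar E_1=O(\eps^3)$, we have $r_G=O(\eps^3)$ and $|u||r_G|\lesssim\eps^5$. This is (P3) with $\delta=\eps^2$.
\end{proof}

\section{Basic estimates}\label{s3}
We fix an admissible profile of amplitude $\delta$ and assume that $\eps$ is small. In this section we treat one species and omit the index $s$. Implicit constants do not depend on the level $\ell$ introduced below.

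\subsection{Level sets}
For $0\le g\le1$ and a function $\psi$ on $\R^2$, put
$$\se[\psi,g]=\int\psi\,(g-\one_{\psi<0})\,dv=\int|\psi|\,|g-\one_{\psi<0}|\,dv .$$

\begin{lemma}\label{lembath}
Let $\psi\in C^2(\R^2)$ satisfy $\nabla^2\psi\ge\frac12I$. Then $|\{|\psi|\le r\}|\le8\pi r$ for all $r>0$, and
\begin{equation}\label{bath}
\Big(\int|g-\one_{\psi<0}|\,dv\Big)^2\le32\pi\,\se[\psi,g].
\end{equation}
\end{lemma}
\begin{proof}
Use polar coordinates with radius $\varrho$, centered at the minimum of $\psi$. Then $\partial_\varrho\psi\ge\varrho/2$, so $\int_{|\psi|\le r}\varrho\,d\varrho\le4r$ on each ray. This gives the first bound. The integral in \eqref{bath} is therefore at most $8\pi r+\se[\psi,g]/r$. It remains to minimize over $r$.
\end{proof}

Enlarge $\Lambda$ so that $\Lambda\ge e\sup M$. Let $\ell_0=-\log\Lambda$, and let $d\omega=e^{-\ell}d\ell$ on $(\ell_0,\infty)$. For $0\le f\le\Lambda$ define
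$$g_\ell=\one_{f>e^{-\ell}},\qquad \psi^0_\ell=\theta(-\log M-\ell)=\tfrac12|w|^2+\theta(Z-\ell).$$
Note that $\psi_\ell^0<0$ exactly where $M>e^{-\ell}$. The substitution $y=e^{-\ell}$ gives
\begin{equation}\label{cake}
f=\int g_\ell\,d\omega,\qquad \int\se[\psi^0_\ell,g_\ell]\,d\omega=\theta\iint_M^f\log\frac yM\,dy\,dv=\theta\int\Big(f\log\frac fM-f+M\Big)dv .
\end{equation}
Set $R_\ell=C_1(1+\ell-\ell_0)$, with $C_1\ge8$ so large that $|\theta(Z-\ell)|\le R_\ell$. Every power of $R_\ell$ is integrable with respect to $\omega$, and
\begin{equation}\label{outer}
\tfrac38|w|^2\le\psi_\ell^0\le|w|^2\qquad\text{for }|w|\ge R_\ell .
\end{equation}

\begin{lemma}\label{lemmom}
Let $0\le f\le\Lambda$ and $H=\iint(f\log(f/M)-f+M)\,dv\,dx$. Then
$$\|f-M\|^2_{L^2_{x,v}}\le2\Lambda H,\qquad \iint(1+|v|^2)|f-M|\,dv\,dx\lesssim H^{1/2}+H .$$
\end{lemma}
\begin{proof}
The first bound holds because $(y\log y)''\ge1/\Lambda$ on $(0,\Lambda]$. For the second, use $1+|v|^2\lesssim|\psi_\ell^0|+R_\ell$ and \eqref{bath} to get
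$$\int(1+|v|^2)|g_\ell-\one_{\psi^0_\ell<0}|\,dv\lesssim\se[\psi_\ell^0,g_\ell]+R_\ell\,\se[\psi_\ell^0,g_\ell]^{1/2}.$$
Integrate in $x$ and $\ell$, and apply the Cauchy--Schwarz inequality and \eqref{cake}.
\end{proof}

\subsection{The weights}
The derivative $\bD\theta=D_t\theta+w\cdot\nabla\theta$ grows with $w$. To remove this growth we evaluate the temperature, to first order, at the guiding center:
$$\theta^\sharp=\theta-\frac{\eps}{\kappa\bar B}\,w\cdot(\nabla\theta)^\perp .$$
Indeed $\bar E+\bar Bv^\perp=\bar Bw^\perp+O(\eps\delta)$ by (P2), so that
\begin{equation}\label{sharp}
\bD\theta^\sharp=D_t\theta+O\big(\eps\delta(1+|w|^2)\big).
\end{equation}
Put
$$\psi_\ell^1=\theta^\sharp(J-\ell)-\psi_\ell^0=(\theta^\sharp-\theta)(J-\ell)+\theta G .$$
By (P1)--(P3) and \eqref{sharp}, there is an integer $p$ such that, for $|w|\le2R_\ell$,
\begin{equation}\label{poly}
\begin{gathered}
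|G|+|\theta^\sharp-\theta|+\sum_{i\le2}|\nabla_v^i\psi_\ell^1|\lesssim\eps\delta R_\ell^p,\\
|\bD\theta^\sharp|\lesssim\delta(1+\eps R_\ell^p),\qquad |\bD J|\lesssim\eps\delta^2R_\ell^p .
\end{gathered}
\end{equation}
Let $\ell_\eps=(\log\eps)^2$. Then $\eps R_\ell^p\to0$ uniformly for $\ell\le\ell_\eps$, while $e^{-\ell_\eps}$ is smaller than any power of $\eps$. Fix a smooth $\chi$ with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The weights are
\begin{equation}\label{weight}
\psi_\ell=\begin{cases}\psi_\ell^0+\chi(|w|/R_\ell)\,\psi_\ell^1,&\ell_0<\ell\le\ell_\eps,\\[2pt] 1+\frac12|w|^2,&\ell>\ell_\eps .\end{cases}
\end{equation}

\begin{lemma}\label{lemw}
For all $\ell>\ell_0$ we have $\nabla_v^2\psi_\ell\ge\frac12I$, and
\begin{align}
|\nabla_v\psi_\ell-w|&\lesssim\eps\delta R_\ell^p\,\one_{|w|\le2R_\ell},\label{w1}\\
|\bD\psi_\ell|&\lesssim\delta|\psi_\ell|+\eps\delta^2R_\ell^p .\label{w2}
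\end{align}
The function $\bar f=\int\one_{\psi_\ell<0}\,d\omega$ is continuous, and
\begin{equation}\label{w3}
\int(1+|v|)\,|\bar f-M(1-G)|\,dv\lesssim\eps^2\delta^2 .
\end{equation}
\end{lemma}
\begin{proof}
The convexity and \eqref{w1} follow from \eqref{poly}. By (P1) and (P2),
\begin{equation}\label{Dw}
\bD\big(\tfrac12|w|^2\big)=-w\cdot(\partial_t+v\cdot\nabla_x)u+\frac\kappa\eps(\bar E+\bar Bu^\perp)\cdot w=O\big(\delta(1+|w|^2)\big).
\end{equation}
This proves \eqref{w2} for $\ell>\ell_\eps$.

Now let $\ell\le\ell_\eps$. On $|w|\le2R_\ell$ the function $\theta^\sharp$ is bounded above and away from zero. So \eqref{poly} gives
\begin{equation}\label{inner}
|\bD(\theta^\sharp(J-\ell))|\lesssim\delta|\theta^\sharp(J-\ell)|+\eps\delta^2R_\ell^p\qquad\text{for }|w|\le2R_\ell .
\end{equation}
For $|w|\le R_\ell$ we have $\psi_\ell=\theta^\sharp(J-\ell)$, and \eqref{inner} is \eqref{w2}. For $|w|\ge R_\ell$ we have $\psi_\ell\ge\frac14|w|^2$ by \eqref{outer}, and we write
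$$\bD\psi_\ell=\chi\,\bD(\theta^\sharp(J-\ell))+(1-\chi)\bD\psi_\ell^0+\psi_\ell^1\,\bD\chi .$$
On the support of $\chi$ we have $|\psi_\ell^1|\le1$ and $|\theta^\sharp(J-\ell)|\lesssim|w|^2$. By \eqref{Dw},
$$|\bD\chi|\lesssim\delta,\qquad |\bD\psi_\ell^0|\lesssim\delta(|w|^2+R_\ell|w|)\lesssim\delta|w|^2 .$$
Together with \eqref{inner}, this proves \eqref{w2}.

Let $R_*=R_{\ell_\eps}$. On the ball $|w|\le R_*$ we have $|G|+\theta|G|\le1$. Hence $J\ge\ell_0$ on this ball, and $J>\ell$ for $R_\ell\le|w|\le R_*$ by \eqref{outer}. It follows that, for $\ell\le\ell_\eps$, $\psi_\ell<0$ holds exactly when $|w|<R_*$ and $J<\ell$. Therefore
$$\bar f=(Me^{-G}-e^{-\ell_\eps})_+\,\one_{|w|<R_*}.$$
This function vanishes near $|w|=R_*$, so it is continuous. Inside the ball,
$$|\bar f-M(1-G)|\lesssim MG^2+e^{-\ell_\eps}.$$
The integral in \eqref{w3} over the complement of the ball is smaller than any power of $\eps$. Since $\delta\ge\eps^2$, \eqref{w3} follows from (P2).
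\end{proof}

\subsection{Comparison with the relative entropy}
\begin{lemma}\label{lemcomp}
For $0\le f\le\Lambda$, set $I=\int\se[\psi_\ell,g_\ell]\,d\omega$ and $I^0=\int\se[\psi_\ell^0,g_\ell]\,d\omega$. Then, at each $(t,x)$,
$$I\lesssim I^0+\eps^2\delta^2,\qquad I^0\lesssim I+\eps^2\delta^2 .$$
\end{lemma}
\begin{proof}
Let $\ell\le\ell_\eps$ and $r=\sup_v|\psi_\ell-\psi_\ell^0|\lesssim\eps\delta R_\ell^p$. We have
$$\se[\psi_\ell,g_\ell]=\se[\psi^0_\ell,g_\ell]+\int(\psi_\ell-\psi_\ell^0)(g_\ell-\one_{\psi_\ell^0<0})\,dv+\int\psi_\ell(\one_{\psi_\ell^0<0}-\one_{\psi_\ell<0})\,dv .$$
The last integrand is supported where $|\psi_\ell|\le r$. By Lemma \ref{lembath},
$$\se[\psi_\ell,g_\ell]\lesssim\se[\psi_\ell^0,g_\ell]+r^2 .$$
The same argument applies with $\psi_\ell$ and $\psi^0_\ell$ exchanged.

For $\ell>\ell_\eps$, the two integrands defining $\se[\psi_\ell,g_\ell]$ and $\se[\psi_\ell^0,g_\ell]$ are comparable on $|w|\ge R_\ell$, by \eqref{outer}. On $|w|\le R_\ell$ both integrals are $O(R_\ell^4)$. We integrate in $\ell$ and use $\int_{\ell>\ell_\eps}R_\ell^4\,d\omega\lesssim\eps^6\le\eps^2\delta^2$.
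\end{proof}

\section{Weighted energy estimates}\label{s4}
Let $\overline\cE$ be the functional \eqref{E} with $(\bar E,\bar B)$ in place of $(E^0,B^0)$.

\begin{proposition}\label{prop}
Fix an admissible profile of amplitude $\delta$ and let $\eps$ be small. Every classical solution with data \eqref{data} satisfies
\begin{equation}\label{stab}
\overline\cE(t)\le C\big(\overline\cE(0)+\eps^2\delta^2\big),\qquad 0\le t\le T/\delta,
\end{equation}
as long as it exists. The solutions of the regularized system satisfy \eqref{stab} up to an error that tends to zero as $\nu\to0$, for fixed $\eps$ and uniformly in $t$. The constant $C$ depends on neither $\eps$ nor $\nu$.
\end{proposition}
\begin{proof}
Let $\bar f_s$ be as in Lemma \ref{lemw}. From now on $\bar\sigma,\bar j$ denote the charge and current of the $\bar f_s$. By \eqref{w3}, the residuals \eqref{res} still satisfy the bound in (P3). Set
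$$\tE=E-\bar E,\qquad \tB=B-\bar B,\qquad \widetilde\sigma=\sigma-\bar\sigma,\qquad \widetilde j=j-\bar j,$$
and
$$\widetilde g_{s,\ell}=g_{s,\ell}-\one_{\psi_{s,\ell}<0},\qquad \se_{s,\ell}=\se[\psi_{s,\ell},g_{s,\ell}].$$
The energy is $\cH=\cH_1+\cH_2$, where
$$\cH_1=\sum_sm_s\iint\se_{s,\ell}\,dx\,d\omega,\qquad
\cH_2=\int\Big(\frac{\lambda^2}{2}|\tE|^2+\frac12\tB^2-\lambda^2\tB\,u\cdot\tE^\perp\Big)dx .$$
Since $\sup\lambda|u|<1$, $\cH_2$ is equivalent to $\|\tE\|^2+\|\tB\|^2$. By \eqref{cake} and Lemma \ref{lemcomp},
\begin{equation}\label{equiv}
\cH\lesssim\overline\cE+\eps^2\delta^2,\qquad \overline\cE\lesssim\cH+\eps^2\delta^2 .
\end{equation}
In Steps 1--3 the solution is classical.

\medskip
\noindent\emph{Step 1. The particles.}
The Vlasov operator of the solution is
$$\mathcal D_s=\bD_s+\frac{\kappa_s}{\eps}(\tE+\tB v^\perp)\cdot\nabla_v .$$
Its flow preserves measure and transports $g_{s,\ell}$. Both $\psi_{s,\ell}$ and $\mathcal D_s\psi_{s,\ell}$ grow at most quadratically in $v$, so
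$$\frac d{dt}\iint\psi_{s,\ell}\,g_{s,\ell}\,dv\,dx=\iint(\mathcal D_s\psi_{s,\ell})\,g_{s,\ell}\,dv\,dx .$$
The function $\min(\psi_{s,\ell},0)$ is Lipschitz with compact support in $v$, and $\mathcal D_s$ is divergence free. So the same identity holds with $\one_{\psi_{s,\ell}<0}$ in place of $g_{s,\ell}$. Subtracting, we get
\begin{equation}\label{level}
\begin{aligned}
\frac d{dt}\int\se_{s,\ell}\,dx={}&\frac{\kappa_s}{\eps}\iint(\tE+\tB v^\perp)\cdot w\;\widetilde g_{s,\ell}\,dv\,dx\\
&+\iint\Big(\bD_s\psi_{s,\ell}+\frac{\kappa_s}{\eps}(\tE+\tB v^\perp)\cdot(\nabla_v\psi_{s,\ell}-w)\Big)\widetilde g_{s,\ell}\,dv\,dx .
\end{aligned}
\end{equation}
By \eqref{w1}, \eqref{w2} and \eqref{bath}, the second line is bounded by a constant times
$$\delta\int\Big(\se_{s,\ell}+R_\ell^{p+1}\big(\eps\delta+|\tE|+|\tB|\big)\se_{s,\ell}^{1/2}\Big)dx .$$
In the first line we use
$$(\tE+\tB v^\perp)\cdot w=\tE\cdot v-u\cdot(\tE+\tB v^\perp),\qquad \int\widetilde g_{s,\ell}\,d\omega=f_s-\bar f_s .$$
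Multiply \eqref{level} by $m_s$, integrate in $\ell$ and sum over $s$. Since $\int R_\ell^{2p+2}d\omega<\infty$, we obtain
\begin{equation}\label{H1}
\frac{d\cH_1}{dt}\le\frac1\eps\int\big(\tE\cdot\widetilde j-u\cdot(\widetilde\sigma\tE+\tB\,\widetilde j^\perp)\big)dx+C\delta(\cH+\eps^2\delta^2).
\end{equation}

\medskip
\noindent\emph{Step 2. The fields.}
The differences satisfy
$$\lambda^2\partial_t\tE-\nabla^\perp\tB=-\frac{\widetilde j}{\eps}-r_A,\qquad \partial_t\tB+\dv\tE^\perp=-r_F,\qquad \lambda^2\dv\tE=\frac{\widetilde\sigma}{\eps}-r_G .$$
Let $\Pi=\frac12(\lambda^2|\tE|^2+\tB^2)I-\lambda^2\tE\otimes\tE$. The balance laws for the energy and the momentum of these fields are
\begin{gather*}
\frac12\frac d{dt}\big(\lambda^2\|\tE\|^2+\|\tB\|^2\big)=-\int\Big(\tE\cdot\Big(\frac{\widetilde j}{\eps}+r_A\Big)+\tB r_F\Big)dx,\\
\partial_t(\lambda^2\tB\tE^\perp)+\dv\Pi=-\Big(\frac{\widetilde\sigma}{\eps}-r_G\Big)\tE-\tB\Big(\frac{\widetilde j}{\eps}+r_A\Big)^\perp-\lambda^2r_F\tE^\perp .
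\end{gather*}
Test the second with $u$ and subtract it from the first. The terms $\lambda^2\tB\,\partial_tu\cdot\tE^\perp$ and $\nabla u:\Pi$ contribute $O(\delta\cH_2)$ by (P1). The residuals contribute $O(\eps\delta^2\cH_2^{1/2})$, because $r_G$ appears multiplied by $u$. Hence
\begin{equation}\label{H2}
\frac{d\cH_2}{dt}\le-\frac1\eps\int\big(\tE\cdot\widetilde j-u\cdot(\widetilde\sigma\tE+\tB\,\widetilde j^\perp)\big)dx+C\delta(\cH+\eps^2\delta^2).
\end{equation}

\medskip
\noindent\emph{Step 3. Conclusion for classical solutions.}
The singular terms in \eqref{H1} and \eqref{H2} cancel, and we are left with
\begin{equation}\label{gron}
\frac{d\cH}{dt}\le C\delta(\cH+\eps^2\delta^2).
\end{equation}
Gronwall's inequality on $[0,T/\delta]$ and \eqref{equiv} give \eqref{stab}.

\medskip
\noindent\emph{Step 4. The regularized system.}
Here $\eps$ is fixed, and $o(1)$ refers to $\nu\to0$. The regularized system conserves the masses and the total energy
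$$\frac12\sum_sm_s\iint|v|^2f_s\,dv\,dx+\frac12\big(\lambda^2\|E\|^2+\|B\|^2\big).$$
The bound $0\le f_s\le\Lambda$ gives
$$\int f_s\,dv\lesssim\Big(\int|v|^2f_s\,dv\Big)^{1/2},\qquad \int|v|f_s\,dv\lesssim\Big(\int|v|^2f_s\,dv\Big)^{3/4}.$$
So $E,B,\sigma$ are bounded in $L^2$ and $j$ is bounded in $L^{4/3}$, uniformly in $t$ and $\nu$. The defect $\eps\lambda^2\dv E-\cK\sigma$ is constant in time. It is the mollified charge of the discarded tail $|v|>1/\nu$ of the data, so it is $o(1)$ in $L^2$.

Repeat Steps 1 and 2. In Step 1, $(\tE,\tB)$ is replaced by $(\cK\tE,\cK\tB)$ plus a term that is uniformly $o(1)$. In Step 2, $(\widetilde\sigma,\widetilde j)$ is replaced by $(\cK\widetilde\sigma,\cK\widetilde j)$ plus a term that is $o(1)$ in $L^2$. By the bounds above, these extra terms contribute $o(1)$. The nonsingular terms are estimated as before, since $\cK$ is a contraction on $L^2$.

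The operator $\cK$ is self-adjoint. Hence the singular terms cancel except for the commutators
$$\frac1\eps\int\big(\tE\cdot[u,\cK]\widetilde\sigma+\tB\,[u\,\cdot,\cK]\,\widetilde j^\perp\big)dx .$$
The kernel of $[u,\cK]$ is bounded by $C\nu$ times the mollifier, whose $L^{4/3}$ norm is $O(\nu^{-1/2})$. By Young's inequality, $[u,\cK]$ maps $L^{4/3}$ to $L^2$ with norm $O(\nu^{1/2})$. Thus \eqref{gron} holds up to $o(1)$, and the proof ends as in Step 3.
\end{proof}

\section{Global existence and the two limits}\label{s5}

\subsection{Global existence}
We recall the construction of \cite{DL,Rein} in our setting. For fixed $\nu$, the force is smooth in $x$ and the data have compact support in $v$. Iteration along characteristics gives a local solution of the regularized system. The conserved energy bounds all $x$-derivatives of $\cK E$ and $\cK B$, and so also the growth of the velocity support. The solution $(f_s^\nu,E^\nu,B^\nu)$ is therefore global.

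Along a subsequence, $f_s^\nu$ converges weakly-$*$ in $L^\infty$, and $(E^\nu,B^\nu)$ converges weakly-$*$ in $L^\infty_tL^2_x$. The bound on second moments gives weak convergence of $f_s^\nu$ in $L^1$ on bounded time intervals. It also gives weak convergence of the charge and the current.

For the nonlinear term we use the averaging lemma of \cite{DL}: if $f$ and $F$ are bounded in $L^2_{\rm loc}$ and $(\partial_t+v\cdot\nabla_x)f=\dv_vF$, then $\int f\phi(v)\,dv$ is bounded in $H^{1/4}_{\rm loc}$ for each $\phi\in C_c^\infty$. The velocity averages of $f_s^\nu$ thus converge strongly in $L^2_{\rm loc}$. The defect in Gauss's law tends to zero. Hence every limit is a weak solution of \eqref{VM}.

\subsection{MHD and KdV limits}
The regularized data satisfy $\overline\cE^{\,\nu}(0)\to\overline\cE(0)$ by dominated convergence. For any time interval $[t_1,t_2]$, the functional $\int_{t_1}^{t_2}\overline\cE\,dt$ is convex and strongly lower semicontinuous, hence weakly lower semicontinuous. By Proposition \ref{prop}, every DiPerna--Lions solution satisfies \eqref{stab} for almost every $t$.

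Apply \eqref{stab} to the profile of Lemma \ref{lemM}. There $\delta=1$ and $\overline\cE=\cE$, which proves Theorem \ref{thmM}.

Apply \eqref{stab} to the profile of Lemma \ref{lemK}. There $\delta=\eps^2$, and
$$\overline\cE\lesssim\cE+\eps^6,\qquad \cE\lesssim\overline\cE+\eps^6 .$$
So $\cE(t)\lesssim\cE(0)+\eps^6$ for $0\le t\le T/\eps^2$. The last assertion of Theorem \ref{thmK} follows from $\|B-B^0\|^2\le\cE$. \qed

\begin{thebibliography}{99}
\bibitem{ASR} D. Ars\'enio and L. Saint-Raymond, \emph{From the Vlasov--Maxwell--Boltzmann system to incompressible viscous electro-magneto-hydrodynamics}, Vol.~1, EMS, 2019.
\bibitem{BS} J. L. Bona and R. Smith, The initial-value problem for the Korteweg--de Vries equation, \emph{Philos. Trans. Roy. Soc. London A} 278 (1975).
\bibitem{Br} Y. Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, \emph{Comm. Partial Differential Equations} 25 (2000).
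\bibitem{BMP} Y. Brenier, N. Mauser and M. Puel, Incompressible Euler and e-MHD as scaling limits of the Vlasov--Maxwell system, \emph{Commun. Math. Sci.} 1 (2003).
\bibitem{CI} C. Cheverry and S. Ibrahim, The relativistic Vlasov Maxwell equations for strongly magnetized plasmas, \emph{Commun. Math. Sci.} 18 (2020).
\bibitem{CGL} G. F. Chew, M. L. Goldberger and F. E. Low, The Boltzmann equation and the one-fluid hydromagnetic equations in the absence of particle collisions, \emph{Proc. Roy. Soc. London A} 236 (1956).
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem{DL} R. J. DiPerna and P.-L. Lions, Global weak solutions of Vlasov--Maxwell systems, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{DLYY} R. Duan, Z. Li, D. Yang and T. Yang, Ionic KdV structure in weakly collisional plasmas, arXiv:2506.23159.
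\bibitem{DYY} R. Duan, D. Yang and H. Yu, KdV limit for the Vlasov--Poisson--Landau system, arXiv:2308.08863.
\bibitem{FL} K. O. Friedrichs and P. D. Lax, Systems of conservation equations with a convex extension, \emph{Proc. Nat. Acad. Sci. USA} 68 (1971).
\bibitem{Ga} C. S. Gardner, Bound on the energy available from a plasma, \emph{Phys. Fluids} 6 (1963).
\bibitem{GM} C. S. Gardner and G. K. Morikawa, Similarity in the asymptotic behavior of collision-free hydromagnetic waves and water waves, Courant Institute report NYO-9082, 1960.
\bibitem{GSR} F. Golse and L. Saint-Raymond, The Vlasov--Poisson system with strong magnetic field, \emph{J. Math. Pures Appl.} 78 (1999).
\bibitem{Gombosi} T. I. Gombosi et al., Semirelativistic magnetohydrodynamics and physics-based convergence acceleration, \emph{J. Comput. Phys.} 177 (2002).
\bibitem{GP} Y. Guo and X. Pu, KdV limit of the Euler--Poisson system, \emph{Arch. Ration. Mech. Anal.} 211 (2014).
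\bibitem{HK} D. Han-Kwan, From Vlasov--Poisson to Korteweg--de Vries and Zakharov--Kuznetsov, \emph{Comm. Math. Phys.} 324 (2013).
\bibitem{JM} J. Jang and N. Masmoudi, Derivation of Ohm's law from the kinetic equations, \emph{SIAM J. Math. Anal.} 44 (2012).
\bibitem{Kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Ration. Mech. Anal.} 58 (1975).
\bibitem{KS} C. F. Kennel and R. Z. Sagdeev, Collisionless shock waves in high $\beta$ plasmas, 2, \emph{J. Geophys. Res.} 72 (1967).
\bibitem{Kr} M. Kruskal, Asymptotic theory of Hamiltonian and other systems with all solutions nearly periodic, \emph{J. Math. Phys.} 3 (1962).
\bibitem{LLS} D. Lannes, F. Linares and J.-C. Saut, The Cauchy problem for the Euler--Poisson system and derivation of the Zakharov--Kuznetsov equation, in \emph{Studies in Phase Space Analysis with Applications to PDEs}, Birkh\"auser, 2013.
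\bibitem{MP} C. Marchioro and M. Pulvirenti, A note on the nonlinear stability of a spatially symmetric Vlasov--Poisson flow, \emph{Math. Methods Appl. Sci.} 8 (1986).
\bibitem{MS} A. B. Mikhailovskii and A. I. Smolyakov, Theory of low-frequency magnetosonic solitons, \emph{Sov. Phys. JETP} 61 (1985).
\bibitem{PL} X. Pu and M. Li, KdV limit of the hydromagnetic waves in cold plasma, \emph{Z. Angew. Math. Phys.} 70 (2019).
\bibitem{PSR} M. Puel and L. Saint-Raymond, Quasineutral limit for the relativistic Vlasov--Maxwell system, \emph{Asymptot. Anal.} 40 (2004).
\bibitem{Rein} G. Rein, Global weak solutions to the relativistic Vlasov--Maxwell system revisited, \emph{Commun. Math. Sci.} 2 (2004).
\bibitem{SR} L. Saint-Raymond, \emph{Hydrodynamic limits of the Boltzmann equation}, Lecture Notes in Math. 1971, Springer, 2009.
\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991).
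\end{thebibliography}
\end{document}
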